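# Square-lattice s = 1/2 XY model at arbitrary exchange anisotropy: Long-range order, the energy gap and the transition at the isotropic point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of the square-lattice $s=\frac12$ $XY$ model with exchange anisotropy $\gamma$ and ratio $R$ of interchain to intrachain coupling. For every $R>0$ and every $0<|\gamma|\le1$ we prove that the model has Ising long-range order and a volume-independent energy gap above two asymptotically degenerate states. The proof uses a cluster representation of two copies of the system and needs neither perturbation theory nor reflection positivity. Whenever the isotropic model is ordered, in particular for $R=1$, we also prove that the transition at $\gamma=0$ is of first order, while the gap is at most $C|\gamma|^{1/2}$. We compare these results with the Jordan–Wigner mean-field theory.

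## 1. Introduction

The $s=\frac12$ $XY$ chain is ordered and gapped for every nonzero exchange anisotropy [1]. No exact solution exists on the square lattice. Derzhko, Verkholyak, Schmidt and Richter [2] treated that case by a two-dimensional Jordan–Wigner transformation with mean-field phase factors. At $R=1$, one version of their approximation gives gapless fermions for all $\gamma$. The other gives a first-order transition at $\gamma=0$, with a metastable phase extending to $\gamma\approx-0.35$. They left open whether this scenario is a property of the spin model.

The purpose of this paper is 1) to prove order and a gap for all $\gamma\neq0$, however weak the anisotropy and the interchain coupling are, and 2) to determine the nature of the transition at $\gamma=0$.

The known proofs of order rest on reflection positivity [3]. Kennedy, Lieb and Shastry [4] treated $R=1$, $\gamma=0$, and the method covers all $\gamma$ at $R=1$ [5]. Its estimates diverge as $R\to0$, and it gives no lower bound on the gap. To our knowledge, a gap has been accessible only through perturbative expansions such as those of Ref. [6]. The first-order character of the transition is the accepted physical picture [7].

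We use several existing ideas. The duplicated system is Ginibre's [8], in the basis of Benassi, Lees and Ueltschi [9]. Lemma 1 extends an inequality of Lebowitz [10], and Lemma 3 builds on the surface-tension argument of Lebowitz and Pfister [11]. Section 4 uses the Ward identities of Aizenman and Simon [12]; see also [13] for Simon–Lieb inequalities in the quantum $XY$ model. Our representation is related to quantum loop models [14] and to the Edwards–Sokal coupling [15]. Lemma 4 adapts the argument of Aizenman, Kesten and Newman [16]. For the classical Ising model, the passage from surface tension to uniqueness of large clusters and exponential decay is carried out in Refs. [17, 18]. Those proofs use the FKG inequality, which we do not have for our measure.

Section 2 states the results, and Section 3 contains the correlation inequalities. Order is proved in Section 4 and the gap in Section 5. Section 6 treats the transition, and Section 7 is a summary.

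## 2. The model. Main results

We place $N=L^2$ spins on the periodic $L\times L$ lattice $\Lambda$, with

$$H_\gamma=-\sum_b J_b\left[(1+\gamma)X_b+(1-\gamma)Y_b\right]. \tag{2.1}$$

Here $X=2s^x$ and $Y=2s^y$. For a bond $b=ij$ we write $X_b=X_iX_j$ and $Y_b=Y_iY_j$. We take $J_b=1$ on horizontal bonds and $J_b=R>0$ on vertical ones. A rotation exchanges $X$ with $Y$ and reverses $\gamma$, so it suffices to consider $\gamma\ge0$. We represent $X$ and $Y$ by real symmetric matrices, so that $W=XY=2is^z$ is real and antisymmetric.

The Hamiltonian commutes with $P_X=\prod_iX_i$ and $P_Y=\prod_iY_i$. In the $Y$ basis, the Perron–Frobenius theorem gives a unique lowest state $\psi_\pm$ in each sector $P_Y=\pm1$. It is positive and translation invariant. Let $E_\pm$ be the two energies and $E_0=\min E_\pm$. Let $E_0+\Delta_L$ be the lowest energy orthogonal to both states, and put

$$m_L=\langle\psi_+|X_i|\psi_-\rangle,\qquad e(\gamma)=\lim_{L\to\infty}E_0/N .$$

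The states $(\psi_+\pm\psi_-)/\sqrt2$ have magnetization $\langle X_i\rangle=\pm m_L$.

**Theorem 1.** *For every $R>0$ and $0<\gamma\le1$,*

$$\liminf_{L\to\infty}m_L>0,\qquad |E_+-E_-|=O(1/N),\qquad \liminf_{L\to\infty}\Delta_L>0 .$$

**Theorem 2.** *Let $L\to\infty$ through even values. Suppose that in the ground state at $\gamma=0$*

$$m_0^2:=\liminf N^{-1}\sum_j\langle X_0X_j\rangle>0, \tag{2.2}$$

*which holds for $R=1$ by Ref. [4]. Then there are $c,C>0$ such that for all $0<\gamma\le\frac12$*

$$e(\pm\gamma)\le e(0)-c\gamma,\qquad \liminf m_L\ge m_0,\qquad \limsup\Delta_L\le C\sqrt\gamma .$$

Below, $u=(i,t)$ is a point of space and imaginary time, and $|u|$ is the maximum norm. The symbol $\int du$ includes the sum over sites, and $\nabla$ consists of the two lattice differences and $\partial_t$. Products of operators are time-ordered. We write $Z=\mathrm{Tr}\,e^{-\beta H_\gamma}$ and $G_\gamma(u)=\langle X_0X_u\rangle$. The limit $\beta\to\infty$ always precedes $L\to\infty$. Positive constants $c,C$ are independent of $L$ and $\beta$.

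## 3. Two copies of the system. Correlation inequalities

Identify the space of two copies of a spin with the real $2\times2$ matrices, so that $(A\otimes B)\rho=A\rho B^T$. The four *letters* $I,X,Y,W$ form an orthogonal basis. Let $x_+,x_-,y_+,y_-$ perform the exchanges $I\leftrightarrow X$, $Y\leftrightarrow W$, $I\leftrightarrow Y$, $X\leftrightarrow W$, respectively, and annihilate the other two letters. Then

$$X\otimes1=x_++x_-,\quad 1\otimes X=x_+-x_-,\quad Y\otimes1=y_+-y_-,\quad 1\otimes Y=y_++y_- . \tag{3.1}$$

The operator $\sigma=X\otimes X$ is diagonal. Its eigenvalue, the *colour*, is $+$ on $I,X$ and $-$ on $W,Y$. The operator $F=X\otimes Y$ reverses colour by the permutation $I\leftrightarrow W$, $X\leftrightarrow Y$.

Consider two systems with pair couplings $J^x,J^y$ and $J'^x,J'^y$, possibly time dependent. We call the pair *ordered* if $|J'^x|\le J^x$ and $0\le J^y\le J'^y$. The first system may contain fixed insertions of $X$ operators, and the second of $Y$ operators. Let $[\,\cdot\,]$ and $[\,\cdot\,]'$ be their unnormalized time-ordered traces. For $\tau=\pm1$ define, with the bond operators at time $t$,

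$$d_b^\tau(t)=\big([X_b][1]'-\tau[1][X_b]'\big)+\big([1][Y_b]'-[Y_b][1]'\big).$$

**Lemma 1.** *For an ordered pair and any products $X_A$, $Y_A$ over space-time points,*

$$[X_A][1]'\ge\big|[1][X_A]'\big|,\qquad [1][Y_A]'\ge\big|[Y_A][1]'\big| . \tag{3.2}$$

*Fix a point $a$, and put $g(u)=[X_aX_u]$ and $g'(u)=[X_aX_u]'$. For $u=(i,t)$, $v=(j,t)$ and $b=ij$,*

$$|g(u)g'(v)-\tau g(v)g'(u)|\le d_b^\tau(t). \tag{3.3}$$

*If $J^y=J'^y$, then away from insertions, for any signs $\tau_b$,*

$$|g\,\partial_tg'-g'\partial_tg|(u)\le2\sum_{b\ni i}J_b^y\,d_b^{\tau_b}(t). \tag{3.4}$$

*Proof.* By (3.1), the evolution and the fixed insertions of the doubled system have nonnegative matrix elements. Moreover $X_A\otimes1\pm1\otimes X_A$ and $1\otimes Y_A\pm Y_A\otimes1$ are polynomials in $x_\pm,y_\pm$ with nonnegative coefficients. This gives (3.2), so both brackets in $d_b^\tau$ are nonnegative.

Inserting factors $\sigma=\pm1$ into a sum of nonnegative terms cannot increase its modulus. The expression in (3.3) is the trace with $\sigma_a\sigma_v(X_b\otimes1-\tau\,1\otimes X_b)$ inserted, so it is bounded by the first bracket. Since $[H,X_i]=2\sum_{b\ni i}J^y_bX_iY_b$, the expression in (3.4) comes from the insertion $2\sum_{b\ni i}J_b^y\sigma_a\sigma_u(1\otimes Y_b-Y_b\otimes1)$. It is bounded by the second brackets. ∎

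In particular, (3.2) contains the known facts [9] that $G_\gamma\geq 0$ increases with $\gamma$ and that

$$\langle X_AX_B\rangle\ge\langle X_A\rangle\langle X_B\rangle,\qquad |\langle X_AY_B\rangle|\le\langle X_A\rangle\langle Y_B\rangle . \tag{3.5}$$

## 4. Long-range order

**Proposition 1.** *For $R>0$ and $0<\gamma\le1$ there is $\mu_\gamma>0$ such that, in the ground state, $\liminf_{L\to\infty}G_\gamma(u)\ge\mu_\gamma$ for all $u$.*

The bound is locally uniform, because $|\partial_tG|\le C$. Write $A_k=\{2^{k-1}<|u|\le2^k\}$ for $k\ge3$.

*Step 1: a lower bound at $\gamma=0$ for odd $L$.* The operator $X_{\Lambda\setminus0}=X_0P_X$ flips an even number of $Y$ spins. Its expectation in $\psi_\pm$ is therefore positive. Since $P_X$ is conserved, (3.5) gives

$$G_0(0,t)\ge\langle X_{\Lambda\setminus0}\rangle^2>0\quad\text{for all }t. \tag{4.1}$$

Let $1\le s<L/2-2$ and $S=\{i:|i|\le s\}$. Take a point $x$ with time coordinate greater than $s$, and consider

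$$\phi(t)=\sum_{i\in S}\langle W_{(i,t)}Y_0X_x\rangle,\qquad |t|\le s .$$

As $[W,Y]=2X$, this function jumps by $2G_0(x)$ at $t=0$. By conservation of $\sum_i s_i^z$, its derivative involves only the operators $X_iY_j-Y_iX_j$ on bonds leaving $S$. We bound the jump by $|\phi(s)|+|\phi(-s)|+\int|\phi'|$ and apply (3.5), using $\langle Y_0Y_u\rangle=G_0(u)$. The result is

$$G_0(x)\le C\,T(s)\sup_{|v|\le s+1}G_0(x-v),$$

$$T(s)=\sum_{i\in S,\ \pm}G_0(i,\pm s)+\int_{-s}^{s}dt\sum_{s-1<|i|\le s+1}G_0(i,t).$$

Maximize over the site of $x$ and take the upper limit as its time tends to infinity. By (4.1), $T(s)\ge1/C$. Integration over $s$ now gives

$$\int_{A_k}G_0\,du\ge c\,2^k\qquad(2^k<L/2-2). \tag{4.2}$$

*Step 2: order for $\gamma>0$ along odd $L$.* Apply Lemma 1 to two copies of $H_\gamma$, with $X_0X_x$ inserted in the first and $a=0$. Then $g(u)=ZG(x-u)$ and $g'(u)=ZG(u)$. Also $Z^2\partial_\gamma G(x)=\sum_bJ_b\int d_b^+dt$. Hence

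$$\partial_\gamma G(x)\ge c\int\big|G(x-u)\nabla G(u)-G(u)\nabla_uG(x-u)\big|\,du . \tag{4.3}$$

Define

$$\chi_\gamma(s)=\int e^{-|x|/s}G_\gamma(x)\,dx,\qquad V_\gamma(s)=\int_{|u|\le s}|\nabla G_\gamma|\,du .$$

For $|u|\le s$, the function $\int e^{-|x|/s^3}G(x-u)\,dx$ is comparable to $\chi(s^3)$, and its gradient is at most $Cs^{-3}\chi(s^3)$. Integrating (4.3) against $e^{-|x|/s^3}$ thus gives $\partial_\gamma\ln\chi(s^3)\ge cV(s)-C$. Therefore

$$\int_0^\gamma V_{\gamma'}(s)\,d\gamma'\le C+C\ln\frac{\chi_\gamma(s^3)}{\chi_0(s^3)} . \tag{4.4}$$

By monotonicity and Helly's theorem, there is a sequence of odd $L$ along which the ground-state functions $G_\gamma$ converge for every $\gamma$. The limit satisfies (4.2), and it satisfies (4.4) by Fatou's lemma.

Since $cs\le\chi_\gamma(s)\le Cs^3$, we have $\int_0^1V_\gamma(2^k)\,d\gamma\le Ck$. By the Borel–Cantelli lemma, almost every $\gamma$ satisfies $V_\gamma(2^k)\le k^3$ for all large $k$. Fix such a $\gamma>0$, and let $a_k$ be the mean of $G_\gamma$ on $A_k$. The Poincaré inequality gives

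$$|a_k-a_{k+1}|\le C4^{-k}\int_{A_k\cup A_{k+1}}|\nabla G_\gamma|\,du . \tag{4.5}$$

Thus $a_k=a_\infty+O(k^34^{-k})$.

Suppose $a_\infty=0$. Then $\chi_\gamma(s)\le Cs\ln^3s$. Put $\bar G=\int_0^\gamma G_{\gamma'}d\gamma'$ and $v_j=\int_{A_j\cup A_{j+1}}|\nabla\bar G|$. Inequality (4.4) improves to $\sum_{j\le n}v_j\le C\ln n$. The means $\bar a_k$ of $\bar G$ tend to zero by monotonicity, while $\bar a_k\ge c4^{-k}$ by (4.2). Applying (4.5) to $\bar G$, we get for large $n$

$$cn\le\sum_{k\le n}4^k\bar a_k\le C\sum_{k\le n}\sum_{j\ge k}4^{k-j}v_j\le C\ln n .$$

This is impossible, so $a_\infty>0$.

Now average the inequality $G(u)\ge G(w)G(w-u)$ over $w\in A_k$. Replacing $G(w-u)$ by $G(w)$ causes an error $O(k^38^{-k})$, so $G_\gamma(u)\ge a_\infty^2$ for all $u$. By monotonicity, $\inf_uG_\gamma(u)>0$ for every $\gamma>0$.

*Step 3: all $L$.* Let $\nu>0$ be the bound of Step 2 at $\gamma/2$. Fix a lattice path $0=j_0,\dots,j_n=j$. For $\gamma'\in[\gamma/2,\gamma]$ and $\eta>0$ put

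$$H^\eta=H_{\gamma'}-\eta\sum_{k=1}^n\sum_iX_iX_{i+j_k}.$$

If only the $k$th term is added, the limiting energy per site drops by at least $\eta\nu$. This follows from the variational principle along the sequence of Step 2. The limiting energy does not depend on the sequence of sizes, so concavity in $\eta$ bounds the perturbed correlation at $j_k$ below by $\nu-o(1)$ for all $L$. Adding the other terms only increases it. Thus $G^\eta(j_k,0)\ge\nu-o(1)$, uniformly in $\gamma'$.

The pair $(H^\eta,H_{\gamma'})$ is ordered, and its two energies per site differ by at most $n\eta$. With normalized traces, the $\gamma'$-derivative of that difference is $N^{-1}\sum_bJ_bd_b^+$. Hence $d_b^+\le Cn\eta$ for some $\gamma'$ and all $b$.

By (3.3), the ratio $G_{\gamma'}/G^\eta$ changes by at most $Cn\eta$ at each step of the path. It equals 1 at the origin. Letting $L\to\infty$ and then $\eta\to0$, we obtain $\liminf G_\gamma(j,0)\ge\nu$.

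Finally, let $\bar X$ be the mean of $X_i$ over a square $S$. The Schwarz inequality and the spectral representation give, for $t\ge0$,

$$G(0,t)\ge\langle\bar X(t)\bar X\rangle\ge\langle\bar X^2\rangle-\tfrac t2\langle[\bar X,[H,\bar X]]\rangle\ge\nu-o(1)-Ct/|S| .$$

Since $S$ is arbitrary and $G(j,t)\ge G(j,0)G(0,t)$, we may take $\mu_\gamma=\nu^2$. ∎

## 5. The energy gap

The case $\gamma=1$ is classical, so fix $0<\gamma<1$. We represent $Z^2$ by random clusters and show that two distinct clusters rarely span the time direction. A low-lying excitation would force two such clusters. Throughout, $L$ is large compared with all fixed scales, and $\beta$ is large depending on $L$.

### 5.1 Cluster representation

By (3.1), $Z^2=\mathrm{Tr}\exp(\beta\sum_b\mathcal L_b)$, where

$$\mathcal L_b=2J_b(1+\gamma)(x_+x_++x_-x_-)+2J_b(1-\gamma)(y_+y_++y_-y_-)$$

acts on the two ends of $b$. Expanding the exponential gives a probability measure $\mathbb P$ on finite sets of *links* $(b,t)$, with a letter on each *segment* into which the links cut the time lines.

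Say that $I,W$ have type 0 and $X,Y$ have type 1. At a link both sites change type. Of the four adjacent segments, the two of each type carry the same letter. The link has weight $2J_b(1+\gamma)$ if all four have the same colour, and $2J_b(1-\gamma)$ otherwise.

Declare each equal-colour link *open* independently with probability $p=2\gamma/(1+\gamma)$. All other links are *closed*. Join segments of equal type at every link, and join all four at an open link. The resulting components are the *clusters*. A closed link has weight $2J_b(1-\gamma)$ whatever the colours are. Therefore, **given the links, the types and the set of open links, the cluster colours are independent fair signs.**

A *voxel* is a site times a unit time interval with integer ends. A *box* is a rectangular array of voxels. The clusters *of a box* are formed using only the parts of segments and the links inside it. For a cube $Q$ and odd $n$, let $nQ$ be the concentric cube $n$ times larger.

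The *core* of a cube is obtained by deleting its outermost sites. A link *belongs* to the cube if it has an end in the core. A cluster *enters* the cube if it meets the core. A cluster that reaches one of the cube's links enters the cube, because it contains segments at both ends of that link.

A cube of side $r$ is *regular* if each bond with an end in it carries between 1 and $C_0r$ links during its time interval. Then at most $M=M(r)$ links belong to it, and at most $2M$ clusters enter it. If all these links are open, only one cluster enters. The cube is *monochrome* if all links belonging to it are equal-colour links.

Call a property of cubes of a given side *$\varepsilon$-rare* if any $k$ disjoint cubes all have it with probability at most $\varepsilon^k$. We use four rules.

1. It suffices to test cubes separated by a fixed multiple of their side, at the price of replacing $\varepsilon$ by $\varepsilon^c$.
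2. A union of $n$ properties, each $\varepsilon$-rare, is $n\varepsilon^{1/n}$-rare.
3. If a cube is tiled by $n$ smaller cubes, it is $(2\varepsilon^\delta)^n$-rare that a fraction at least $\delta$ of them have a given $\varepsilon$-rare property.
4. Let a property $\mathcal A$ select a nonempty set of regular cubes of side $r$, with neither $\mathcal A$ nor the selection depending on colours. Put $\kappa=4^{-M(r)}$. If "$\mathcal A$ holds and a fraction at least $\kappa/4$ of the selected cubes are monochrome" is $\varepsilon$-rare, then $\mathcal A$ is $(4/\kappa)\varepsilon^{\kappa/4}$-rare.

The first rule follows by passing to a subfamily, and the next two are union bounds. For the fourth, suppose that $k$ cubes have $\mathcal A$ and resample the colours. Each selected cube is monochrome with probability at least $\kappa$. With probability at least $\kappa/2$, the mean of the $k$ monochrome fractions is therefore at least $\kappa/2$. In that case at least $\kappa k/4$ of the fractions are at least $\kappa/4$, and a union bound applies.

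**Lemma 2.** *For suitable $C_0$ and all large $r$, irregularity is $e^{-cr}$-rare.*

*Proof.* Choose one bond in each of $k$ separated cubes. Doubling the couplings on these $k$ bond intervals multiplies $Z$ by at most $e^{Crk}$, by the Dyson series and Hölder's inequality for traces. So their total number of links $n$ satisfies $\mathbb E\,2^n\le e^{Crk}$. For large $C_0$ this controls an excess of links.

The probability that these intervals carry no link is $(Z_0/Z)^2$, where the couplings are switched off there in $Z_0$. The expansion is positive, so $Z_0$ is at most the partition function in which only $J^x$ is lowered there, to $(1+\gamma/2)J_b$. During that lowering, the mean of $X_b$ is at least $\langle X_b\rangle_{\gamma/2}\ge c$, by (3.2) and Proposition 1. Hence $Z_0\le Ze^{-crk}$.

Sum over the $(Cr^2)^k$ choices of bonds and use rules 1 and 2. ∎

### 5.2 The cost of disconnection

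A *pattern* assigns $+$, $-$ or $0$ to each boundary voxel of a box. It is *realized* if no cluster of the box meets both a $+$ voxel and a $-$ voxel. Let $z$ be its number of zeros. Let $\Phi$ count the axis-parallel rows through the box, not contained in a face, whose end voxels have opposite nonzero signs.

**Lemma 3.** *Take boxes with sides at most $w$ and mutual distances at least $10w$, each with a pattern. The probability that all patterns are realized is at most*

$$\exp\Big(C\sum z-c\sum\Phi\Big),$$

*where $c$ and $C$ do not depend on $w$.*

*Proof.* Inside each box, reverse the colours of its clusters that meet a $-$ voxel. This map is injective and preserves the weights of internal links.

For the symbols $+,-,0$ put $\Pi_i=1,\ F_i,\ 1+F_i$, respectively. Modify the doubled evolution by inserting $\Pi_i$ where a time line enters or leaves a box. Also replace $\mathcal L_b$ by $\Pi_i\mathcal L_b\Pi_i$ on each bond leaving a box from site $i$. Every recoloured configuration occurs in the modified trace $\tilde Z$ with at least its original weight. So the probability is at most $\tilde Z/Z^2$.

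Expand all modifications at the zeros in a Dyson series. Since $F=X\otimes Y$, this writes $\tilde Z$ as a combination of products $Z_1Z_2$, with total absolute coefficient at most $e^{C\sum z}$. Each factor is a one-copy trace with Pauli insertions and reversed couplings. At the $-$ voxels, $Z_2$ has $J^x$ reversed on the outgoing bonds and $Y$ inserted on the time faces. Its other insertions lie in zero voxels or just outside the boxes.

In the $X$ basis, insertions of $X$ and reversals of $J^y$ contribute only signs. In the $Y$ basis the same is true of insertions of $Y$ and reversals of $J^x$. Dropping signs in this order gives

$$|Z_1|\le Z,\qquad |Z_2|\le Z'\le Z,$$

where $Z'$ retains only the reversals of $J^x$ and the $Y$ insertions of $Z_2$. It remains to prove that $Z'\le Ze^{-c\sum\Phi}$.

We may assume $Z'>0$. Replace $\gamma$ by $\gamma'\in[\gamma/2,\gamma]$ in both systems; $Z'$ stays positive. The pair is ordered, and

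$$\partial_{\gamma'}\ln\frac Z{Z'}=\frac1{ZZ'}\sum_bJ_b\int d_b^{\tau_b}\,dt, \tag{5.1}$$

where $\tau_b(t)$ is the sign of $J'^x_b(t)$.

Close each row counted by $\Phi$ into a rectangle outside its box. Use a rectangle at fixed time for a spatial row. Choose the rectangles of parallel rows in one plane to be nested, with their three return sides at distance between 2 and $w+3$ from the box. Time translation through a unit interval gives a family of rectangles for each row. In total, each bond interval and each time line is used with bounded multiplicity.

Every rectangle passes through exactly one reversed bond or $Y$ insertion. Choose $a$ on it and put $f=Zg'/(Z'g)$, so that $f(a)=1$. By Proposition 1, $g/Z\ge\mu_{\gamma/2}/2$ on the rectangle. The function $f$ changes sign across a $Y$ insertion. On a bond, (3.3) controls $f(v)-\tau_bf(u)$.

After one circuit $f$ has returned to 1, despite one sign reversal. The increments controlled by (3.3) and (3.4) must therefore add up to at least 2. Integrating over all rectangles shows that (5.1) is at least $c\sum\Phi$. Now integrate over $\gamma'$, using $Z'\le Z$ at $\gamma/2$. ∎

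### 5.3 The dominant cluster

Tile a cube $B$ of side $K$ by *cells* of side $r$. A cluster of $B$ is *long* if it reaches the boundary of $B$. A regular cell is *shared* if two long clusters enter it.

**Lemma 4.** *Fix $r,\delta,\varepsilon$. For large $K$, it is $\varepsilon$-rare that more than a fraction $\delta$ of the cells are shared.*

*Proof.* By Lemma 2 we may assume that $B$ is regular. Then at most $CK^2$ segments reach its boundary. Condition on the links and letters. The equal-colour links are now open independently.

Call a regular monochrome cell *active*. If $n$ links belong to it, give it the centred score

$$h=p^n-\mathbf 1[\text{all }n\text{ links are open}].$$

For a union $U$ of clusters, let $n(U)$ count the active cells it enters, and let $h(U)$ be their total score.

Explore from one boundary segment, or from all of them, revealing all links of a cell when it is first entered. The accumulated score is a martingale with increments bounded by 1. By the Azuma inequality and a union bound, outside an event of probability $CK^5e^{-\sqrt K/2}$,

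$$|h(U)|\le K^{1/4}\sqrt{n(U)}$$

for every long cluster and for the union of all long clusters.

A shared active cell is not fully open, so its score is at least $p^M$. Summing over long clusters $\mathcal C$, we obtain

$$p^M\,\#\{\text{shared active cells}\}\le\sum_{\mathcal C}h(\mathcal C)-h\Big(\bigcup\mathcal C\Big)\le C(r)K^{11/4}.$$

The last step uses the Schwarz inequality, $\sum n(\mathcal C)\le2MK^3$, and the bound $CK^2$ on the number of long clusters.

The exceptional events are conditionally independent in disjoint cubes. Since $K^{11/4}=o(K^3)$, rule 4 completes the proof. ∎

**Lemma 5.** *For every $\varepsilon>0$ there are arbitrarily large $\ell$ and a notion of a good cube of side $\ell$, not depending on colours, with these properties.*

*(a) Not being good is $\varepsilon$-rare.*

*(b) If $Q$ is good, then $5Q$ is regular and has a distinguished cluster $\mathcal G(Q)$ that meets $Q$.*

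*(c) If two good cubes share a face, their distinguished clusters intersect.*

*Proof.* Put $\theta=1/200$. Let $\delta$ be small, and $n=\lceil1/\delta\rceil$. Starting from $\rho_1=1$, choose scales $\rho_j<r_j<K_j$ for $j\le n+1$, each dividing the next, as follows:

- take $r_j\ge\rho_j/\delta$ so large that irregularity is $4^{-1/\delta}$-rare;
- take $K_j$ from Lemma 4 with parameters $r_j,\delta,4^{-1/\delta}$;
- put $\rho_{j+1}=2K_j$.

Let $\ell$ be a large multiple of $K_{n+1}$. Call $Q$ *tame* if $5Q$ is regular and, for each $j$, at most a fraction $3\delta$ of its $r_j$-cells are irregular or shared within their $K_j$-cube. By rules 1–3, not being tame is arbitrarily rare for large $\ell$.

Let $Q$ be tame. In $5Q$ there are at most $C\ell^3$ pairs consisting of a voxel and a cluster meeting it. So for some $j\le n$, at most $C\delta\ell^3$ voxels meet an *intermediate* cluster, meaning one with diameter in $[\rho_j,\rho_{j+1})$. Fix the first such $j$, and call clusters of diameter at least $\rho_{j+1}$ *large*.

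Every piece of a large cluster in a $K_j$-cube is long. Hence at most one large cluster enters a regular unshared $r_j$-cell. Put such cells in the same class when the same large cluster enters them. Every remaining cell forms a class by itself. Call $Q$ *good* if it is tame and one class contains a fraction at least $1-\theta$ of the cells of $3Q$.

Suppose that $Q$ is tame but not good. We can give signs to the classes so that each sign occupies a fraction at least $\theta$ of $3Q$. Give each voxel the sign of its cell, but replace it by 0 in any of these cases:

- the cell is irregular or shared;
- the voxel is within $\rho_j+2$ of the boundary of its cell;
- the voxel meets an intermediate cluster.

There are at most $C\delta\ell^3$ zeros. No cluster meets both signs: a small one cannot join nonzero voxels of different cells, and a large one meets nonzero voxels of only one class.

Two independent uniform voxels of $3Q$ lie in cells of opposite signs with probability at least $\theta$. Changing one coordinate at a time, we find an axis for which two uniform voxels on a uniform row do so with probability at least $\theta/3$.

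Now choose a random box. Its two faces perpendicular to that axis are independent uniform layers in the range of $3Q$. Its other four faces are uniform layers in the corresponding margins of $5Q\setminus3Q$. The induced pattern is realized. Its mean $\Phi$ is at least $(3\theta-C\delta)\ell^2$, and its mean $z$ is at most $C\delta\ell^2$. Since always $\Phi\le25\ell^2$, some choice has

$$\Phi\ge\theta\ell^2,\qquad z\le C\delta\ell^2 .$$

Apart from its zeros, the pattern is constant on $r_1$-cells. So there are at most $(5\ell)^6\exp(C\delta\ln(1/\delta)\,\ell^2)$ such boxes with patterns. For small $\delta$, Lemma 3 and a union bound show that being tame but not good is $e^{-c\ell^2}$-rare. This proves (a).

For good $Q$, let $\mathcal G(Q)$ be the large cluster of the dominant class. It meets $Q$ because $\theta<1/27$, which gives (b). It enters a fraction at least $1-\theta$ of the $r_{n+1}$-cells of $3Q$, and its pieces in $K_{n+1}$-cubes are long. For neighbouring good cubes $Q,Q'$, some regular unshared $r_{n+1}$-cell of $3Q\cap3Q'$ is therefore entered by both distinguished clusters. They contain the same long piece, which proves (c). ∎

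### 5.4 Uniqueness of large clusters

Call a cube $D$ of side $s$ *simple* if exactly one cluster of diameter at least $s$ meets $3D$, and this cluster meets $D$.

**Lemma 6.** *There are $\ell,c>0$ such that, for large $s=n\ell\le L/100$, not being simple is $e^{-cs}$-rare.*

*Proof.* Thin the configuration by closing each open link independently with probability $\eta$. Tile $5D$ by blocks $Q$ of side $\ell$. Call $Q$ *sound* if it is good, $3Q$ is regular, and the thinning changes nothing in $5Q$. Choosing $\ell$ large and then $\eta$ small makes unsoundness as rare as we wish.

Call blocks $*$-adjacent if they touch, even at a corner. The number of $*$-connected sets of $k$ blocks containing a given block is at most $C^k$. By a union bound, we may assume the following, up to an $e^{-cs}$-rare exception:

> Every $*$-connected set of at least $n/20$ blocks has a majority of sound blocks.

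Planar duality then gives a face-connected sound path across a layer of $5D$. Let $\mathcal S$ be its face-connected sound component, and let $U$ be a face-connected component of the complement of $\mathcal S$. The set $\partial U$ of blocks of $U$ adjacent to $\mathcal S$ is unsound. It is also $*$-connected: in a box, a connected set with connected complement has a $*$-connected inner boundary [19].

Hence $|\partial U|<n/20$. The complement of the smallest box containing $\partial U$ is connected and meets $\mathcal S$, so it avoids $U$. Thus $U$ has diameter less than $n/20$ blocks, and $\mathcal S$ meets $D$. By Lemma 5, all $\mathcal G(Q)$ with $Q\in\mathcal S$ lie in one cluster $\mathcal G$ of the thinned configuration in $7D$. It meets $D$ and has diameter at least $s$.

Suppose that a cluster of diameter at least $s$ meets $3D$ and does not contain $\mathcal G$. It contains a path in $5D$ of diameter at least $s/2$. Follow the blocks of this path from its first to its last visit to $\mathcal S$, replacing each excursion into a component $U$ by $\partial U$. We get a $*$-connected set of at least $n/3$ blocks. Its sound blocks lie on the path and in $\mathcal S$, and there are at least $n/6$ of them.

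For each such block $Q$, both the path and $\mathcal G$ enter the regular cube $3Q$. At least $n/162$ of these cubes belong to one of the 27 tilings by cubes $3Q$. By rule 4 it suffices to bound the event that $cn$ of them are also monochrome.

Condition on the links, the letters and the thinned configuration. Each equal-colour link that is closed after thinning was originally open with probability at least $p\eta$, independently of the others. Fix a tiling and two segments in its regular cubes, one to specify $\mathcal G$ and one to specify the other cluster. There are at most $Cs^6$ choices.

Explore the other cluster in $7D$, revealing all links of a cube when it is first entered. Whenever this cube is regular, monochrome and entered by $\mathcal G$, all its links are open with conditional probability at least $(p\eta)^{M(3\ell)}$. That would join the two clusters. The probability of avoiding this $cn$ times is at most $e^{-c's}$. The explorations are conditionally independent for disjoint cubes $7D$, which proves the lemma. ∎

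### 5.5 Proof of Theorem 1

Take $s=\ell\lfloor L/(100\ell)\rfloor$. Let $\mathcal T$ be the event that two distinct clusters each meet every time slice.

Suppose that all $N$ spatial translates of a cube of side $s$ are simple. Neighbouring translates then have the same large cluster, so $\mathcal T$ cannot occur. Applying Lemma 6 in disjoint time slabs gives

$$\mathbb P(\mathcal T)\le(Ne^{-cs})^{\lfloor\beta/s\rfloor}\le e^{-2\Delta\beta}, \tag{5.2}$$

with $\Delta>0$ independent of $L$.

Let $\psi,\psi'$ be orthogonal real eigenvectors in the same sector of $P_Y$, with energies $E\ge E'$. Expand $\rho=\psi\psi'^T-\psi'\psi^T$ in strings of letters. Since $\rho^T=-\rho$, each string contains an odd number of letters $W$. Since $P_Y\rho P_Y=\rho$, each also contains an odd number of letters $X$.

Within any cluster, the parity of the number of $W$'s is the same in every time slice, and likewise for $X$. These letters have opposite colours. So if both total numbers are odd at time zero, $\mathcal T$ occurs. Taking the trace over such strings, we find

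$$e^{-\beta(E+E')}\le Z^2\,\mathbb P(\mathcal T).$$

As $\beta\to\infty$, (5.2) yields $E+E'-2E_0\ge2\Delta$. Choosing $\psi'=\psi_\pm$ proves $\Delta_L\ge\Delta$.

The spectral representation now gives $G(0,t)\le m_L^2+e^{-\Delta t}$. By Proposition 1, $\liminf m_L^2\ge\mu_\gamma$. Finally, with $M^x=\sum_iX_i$, the standard double-commutator estimate [20] reads

$$N^2m_L^2\,|E_+-E_-|\le\tfrac12\langle[M^x,[H,M^x]]\rangle\le CN . \qquad∎$$

## 6. The transition driven by the exchange anisotropy

We prove Theorem 2. Here $L$ is even, all correlations are at equal times, and $c,C$ are independent of $\gamma$.

We use the infrared bound [3–5], which is valid for direction-dependent nearest-neighbour couplings. It states that the ground-state Fourier transform obeys

$$0\le\hat G_\gamma(k)\le C/|k|,\qquad k\ne0,\quad|\gamma|\le\tfrac12 . \tag{6.1}$$

*The magnetization.* The gap and the double-commutator estimate give $\langle(M^x)^2\rangle_\gamma\le N^2m_L^2+CN/\Delta_L$. The left side increases with $\gamma$, so $\liminf m_L\ge m_0$.

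*The cusp in the energy.* Put

$$O=\sum_bJ_b(X_b-Y_b),\qquad q_L=\langle O\rangle_\gamma/N,$$

so that $q_L=-\partial_\gamma E_0/N$ for almost every $\gamma$. By (3.5), (2.2) and (6.1),

$$G_\gamma(j)\ge G_0(j)\ge\frac1N\sum_wG_0(w)G_0(j-w)=\frac1{N^2}\sum_k\hat G_0(k)^2e^{ikj}\ge m_0^4-o(1).$$

The pair $(H_\gamma,H_{-\gamma})$ is ordered. With normalized traces it has $0\le d_b^+=2\langle X_b-Y_b\rangle_\gamma\le Cq_L$. Applying (3.3) along a path gives

$$G_{-\gamma}(j)\ge\tfrac12m_0^4-C|j|\,q_L . \tag{6.2}$$

For even $L$, positivity implies $P_X\psi_\pm=\psi_\pm$. The operator $\sum_iY_i$ anticommutes with $P_X$, so it maps a ground state to states above the gap. Hence $\hat G_{-\gamma}(0)\le C/\Delta_L$, which stays bounded as $L\to\infty$ by Theorem 1.

Together with (6.1), this bounds the mean of $G_{-\gamma}(i-j)$ over an $n\times n$ square by $C/n+o(1)$. Fix $n$ large and compare with (6.2). We get $\liminf q_L\ge c$, uniformly in $0<\gamma\le\frac12$. Integration gives $e(\gamma)\le e(0)-c\gamma$, and $e$ is even.

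*The closing of the gap.* Let $M^z=2\sum_is_i^z$ and $O'=\sum_{b=ij}J_b(X_iY_j+Y_iX_j)$. Then

$$[H,M^z]=4i\gamma O',\qquad[M^z,O']=-4iO .$$

It follows that

$$\langle M^z(H-E_0)M^z\rangle=8\gamma Nq_L,$$

$$\langle M^z(H-E_0)^3M^z\rangle=8\gamma^2\langle[O',[H,O']]\rangle\le C\gamma^2N .$$

Since $M^z$ also anticommutes with $P_X$, only energies above the gap contribute. The ratio of these moments gives $\Delta_L^2\le C\gamma/q_L$. ∎

We can now compare with Ref. [2], assuming (2.2). The discontinuous change of the ordering axis at $\gamma=0$ is correct, and so is the cusp in the energy. The $x$-ordered state, however, is not protected by an energy barrier when $\gamma$ becomes negative.

To see this, take a limit of $(\psi_++\psi_-)/\sqrt2$ as $L\to\infty$ and then $\gamma\downarrow0$. Rotate it by an angle $\vartheta$ about the $z$ axis. Since $\langle O'\rangle=0$ by symmetry, its energy per site under $H_\gamma$ is exactly

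$$e(0)-\gamma q\cos2\vartheta,\qquad q=-e'(0+)>0 .$$

For every $\gamma<0$ this decreases monotonically from $\vartheta=0$ to $\vartheta=\pi/2$. The decoupling in Ref. [2] keeps the order parameter on a coordinate axis, so it does not test this instability.

## 7. Summary

The square-lattice $s=\frac12$ $XY$ model is ordered and gapped for every nonzero exchange anisotropy and every positive interchain coupling. The gapless fermion bands of the $XY$ version of the Jordan–Wigner approximation are therefore artifacts for $\gamma\ne0$.

For $R=1$, and for any $R$ at which the isotropic model is ordered, the transition at $\gamma=0$ is of first order. It is accompanied by a closing gap, and the order parameter can turn without crossing a barrier.

Two questions are not settled here. We have not proved (2.2) for small $R$. Our lower bound on the gap is also not explicit, so it does not match the upper bound $C|\gamma|^{1/2}$, which is the order predicted by spin-wave theory.
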